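\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,hyperref,a4wide}

\newcommand{\SO}[1]{\mathsf{SO}(#1)}
\newcommand{\SU}[1]{\mathsf{SU}(#1)}
\newcommand{\Sp}[1]{\mathsf{Sp}(#1)}
\newcommand{\Spin}[1]{\mathsf{Spin}(#1)}
\newcommand{\U}[1]{\mathsf{U}(#1)}
\newcommand{\SUU}[2]{\mathsf{S}(\U{#1}\U{#2})}
\newcommand{\G}{\mathsf{G}_2}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\m}{\mathrm{m}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\H}{\mathbb H}
\newcommand{\CP}{\C\mathrm P}
\newcommand{\HP}{\H\mathrm P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Homogeneous hypersurfaces of compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
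We classify the isometric cohomogeneity one actions on simply connected compact semisimple Lie groups up to orbit equivalence. We deduce that every homogeneous hypersurface of a compact homogeneous Riemannian manifold is a lift of a hypersurface from an explicit list. We also classify the cohomogeneity one actions on reducible symmetric spaces of compact type. This was the last open case, both for cohomogeneity one actions on symmetric spaces and for polar actions on symmetric spaces of compact type.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A connected hypersurface of a compact Riemannian manifold $M$ is called \emph{homogeneous} if it is an orbit of a closed group of isometries of $M$. The action of that group then has \emph{cohomogeneity one}. In a round sphere these hypersurfaces are the principal orbits of the isotropy representations of symmetric spaces of rank two~\cite{HL}. Their existence requires a large isometry group, so homogeneous ambient manifolds are the natural setting for a classification.

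Most of what is known concerns symmetric spaces. After work on the projective spaces~\cite{Ta,DA,Iw}, Kollross~\cite{K02} treated all irreducible spaces of compact type. The classification for noncompact type was recently finished by Sanmart\'in-L\'opez and Solonenko~\cite{SLS}, and Otero, Solonenko and Tamaru~\cite{OST} reduced spaces of mixed type to spaces of a single type.

This leaves the reducible spaces of compact type. They carry actions that mix the factors, such as that of $\Spin9$ on $S^{15}\times S^8$~\cite{DK}. Kollross~\cite{K17} proved that an indecomposable hyperpolar action on such a space has the orbits of a Hermann action unless its cohomogeneity is one. He gave examples in the excluded case and asked for their classification. The problem is described in~\cite{OST} as the only remaining obstacle to a classification on all symmetric spaces. For products of two spheres, the answer can be read off from the list of representations of cohomogeneity three~\cite{HL,St}; see also~\cite{W}.

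For non-symmetric spaces there are results on particular families. The strongly isotropy irreducible spaces are covered by~\cite{K02}. Gorodski, Kollross and Rodr\'iguez-V\'azquez~\cite{GKR} showed that the homogeneous hypersurfaces of the real, complex and quaternionic Stiefel manifolds are preimages of homogeneous hypersurfaces of Grassmannians.

In this paper we treat all compact homogeneous spaces, with arbitrary invariant metrics. A cohomogeneity one action on a product is \emph{indecomposable} if it is transitive on every proper subproduct. Any other such action arises from an indecomposable one by multiplying its orbits with further factors.

We describe the actions by labelled graphs. A \emph{diagram} is a finite connected graph with the following data. Each edge $e$ carries a simply connected compact simple Lie group $G_e$, and its two ends are called its left and right \emph{side}. A vertex of valence one, called a \emph{tip}, carries a proper subgroup of the adjacent $G_e$. Any other vertex, called a \emph{node}, carries a simple group $S$ and an embedding $S\subset G_e$ for each adjacent side.

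The group of a tip is its label. The group of a node is the product of $S$ with the centralizers $Z_{G_e}(S)$, one for each adjacent side. These groups act on the adjacent $G_e$ by left or right translations, according to the side. Their product is the \emph{group of the diagram}, and it acts isometrically on $\prod_eG_e$. For example, the path $C\subset G_1\supset S\subset G_2\supset D$ with edges $G_1,G_2$ and node $S$ gives the action
\[
(c,s,z_1,z_2,d)\cdot(g_1,g_2)=(c\,g_1z_1^{-1}s^{-1},\ sz_2\,g_2\,d^{-1}),\qquad z_i\in Z_{G_i}(S).
\]
To \emph{subdivide} an edge $G_e$ is to replace it by two edges $G_e$ joined by a node $G_e$.

A \emph{tower} over $S$ is one of the chains $S\subset H_1\subset\dots\subset H_k\supset D$ in Table~\ref{t:towers}. It has edges $H_1,\dots,H_k$, a node $H_i$ between $H_i$ and $H_{i+1}$, and the tip $D$, and it is attached at a node $S\subset H_1$. In the table, $\Spin7\subset\SO8$ and $\Spin9\subset\SO{16}$ are the spin representations, and the column $R$ is explained in Subsection~\ref{ss:branches}. Finally, let $V_1,V_2,V_3$ be the three irreducible $8$-dimensional representations of $\Spin8$, and let $\Spin k_i$ be the stabilizer of $8-k$ orthonormal vectors in $V_i$.

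\begin{table}[ht]\centering\scriptsize
\renewcommand{\arraystretch}{1.3}\setlength{\tabcolsep}{3pt}
\begin{tabular}{|r|l|l|l|l|}\hline
 & $S$ & $R$ & $H_1\subset\dots\subset H_k\supset D$ & $C$\\ \hline\hline
1 & $\SU n$, $n\ge3$ & $\U{n-1}$ & $\SO{2n}\supset\SO{2n-1}$ & $\SUU p{n-p}$, $\SO n$,\\
 &&&& $\SU2\otimes\SU{n/2}$ ($n\ge6$ even),\\
 &&&& $\SU5$ ($n=10$), $\Spin{10}$ ($n=16$)\\ \hline
2 & $\Sp n$, $n\ge2$ & $\Sp{n-1}\Sp1$ & $\SO{4n}\supset\SO{4n-1}$ & $\Sp p\Sp{n-p}$, $\U n$,\\
 &&&& irreducible $\Sp1$ ($n=2$)\\ \hline
3 & $\Sp n$, $n\ge2$ & $\Sp{n-1}\U1$ & $\SU{2n}\supset\U{2n-1}$ & $\Sp p\Sp{n-p}$\\
 &&& $\SU{2n}\subset\SO{4n}\supset\SO{4n-1}$ &\\
 &&& $\Spin7\supset\G$ \ ($n=2$) &\\
 &&& $\Spin7\subset\SO8\supset\SO7$ \ ($n=2$) &\\ \hline
4 & $\Sp2$ & $\Sp1$ & $\SU4\subset\Spin7\supset\G$ & $\Sp1\Sp1$\\
 &&& $\SU4\subset\Spin7\subset\SO8\supset\SO7$ &\\ \hline
5 & $\SU4$ & $\SU3$ & $\Spin7\supset\G$ & $\U3$, $\SUU22$\\
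 &&& $\Spin7\subset\SO8\supset\SO7$ &\\ \hline
6 & $\Spin7$ & $\G$ & $\SO8\supset\SO7$ & $\G$, $\U3$, $\Spin3\Spin4$\\ \hline
7 & $\Spin9$ & $\Spin7$ & $\SO{16}\supset\SO{15}$ & $\Spin p\Spin{9-p}$, $p\le3$\\ \hline
8 & $\G$ & $\SU3$ & $\SO7\supset\SO6$ & $\SU3$, $\SO4$\\ \hline
9 & $\G$ & $\U2$ & $\SO7\supset\SO5\SO2$ & none\\ \hline
10 & $\SO{2n-1}$, $n\ge4$ & $\U{n-1}$ & $\SO{2n}\supset\U n$ & $\SO{2n-2}$, $\G$ ($n=4$)\\ \hline
11 & $\SO{4n-1}$, $n\ge2$ & $\Sp{n-1}\Sp1$ & $\SO{4n}\supset\Sp n\Sp1$ & $\SO{4n-2}$\\ \hline
12 & $\SU{2n-1}$, $n\ge3$ & $\Sp{n-1}\U1$ & $\SU{2n}\supset\Sp n$ & $\U{2n-2}$\\ \hline
13 & $\SO{15}$ & $\Spin7$ & $\SO{16}\supset\Spin9$ & $\SO{14}$\\ \hline
\end{tabular}
\medskip
\caption{Towers over $S$, their residues $R$, and the maximal subgroups $C$ of cohomogeneity one on $S/R$.}\label{t:towers}
\end{table}

We call a diagram \emph{standard} if it is obtained by subdividing edges, any number of times, from one of the following:
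\begin{enumerate}
\item[(a)] a single edge $C\subset S\supset D$, where $C\times D$ acts with cohomogeneity one on the simple group $S$ (these actions are classified in~\cite[Theorem~B]{K02});
\item[(b)] a loop giving the conjugation action of $\SU2$, or the conjugation action of $\SU3$ twisted by an outer automorphism;
\item[(c)] an edge $S$ with a tip $C$ at one side and a tower over $S$ at the other, taken from the same row of Table~\ref{t:towers};
\item[(d)] two towers over the same group $S$, joined at a node $S$ or by an edge $S$, taken from one of the pairs of rows
\begin{equation}\label{eq:pairs}
(1,1),\ (1,5),\ (1,12),\ (2,2),\ (2,3),\ (2,4),\ (6,6),\ (6,10),\ (8,8);
\end{equation}
\item[(e)] the path $\Spin6\subset\Spin7_1\subset\Spin8\supset\Spin7_2\supset\Spin6$, with three edges and nodes $\Spin7_1$, $\Spin7_2$;
\item[(f)] three edges $\Spin8$ meeting at a node $\Spin8$, with tips $\Spin7_1$, $\Spin7_2$, and either $\Spin7_3$ or $\Spin6_3\Spin2$.
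\end{enumerate}
For instance, row~1 with $C=\SO n$ gives an action on $\SU n\times\SO{2n}$. Its orbits are the level sets of $|z_1^2+\dots+z_n^2|$, where $z=g_1g_2e_1\in\C^n$.

We can now state our results.

\begin{thm}\label{thm:groups}
Let $G$ be a simply connected compact semisimple Lie group with a biinvariant metric. Every indecomposable cohomogeneity one action on $G$ has the same orbits as the group of a standard diagram whose edges are the simple factors of $G$. Conversely, the group of every standard diagram acts indecomposably and with cohomogeneity one.
\end{thm}

The repetitions in this list are determined in Proposition~\ref{prop:max}.

Up to a finite covering, a compact homogeneous Riemannian manifold has the form $M=G/H$ with $H$ connected, where $G=T\times\prod_eG_e$ is a product of a torus and simply connected simple groups. Taking $G$ to cover the identity component of the original isometry group, we account for all isometric actions. The next theorem extends the lifting result of~\cite{GKR} from Stiefel manifolds to all these spaces.

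\begin{thm}\label{thm:hom}
Let $M=G/H$ be as above, and let the closed connected subgroup $L\subset G$ act on $M$ with cohomogeneity one. Then there are a quotient $G'$ of $G$, a homogeneous fibration $\pi\colon M\to G'/K$ and a subgroup $L'\subset G'$ such that the $L$-orbits are the preimages of the $L'$-orbits, and one of the following holds:
\begin{enumerate}
\item[(i)] $G'$ is a circle, and $K$ and $L'$ are trivial;
\item[(ii)] $G'$ is the product of the edges of a standard diagram in which each vertex meets only left sides or only right sides. The groups $L'$ and $K$ are the products of the groups of the left and of the right vertices, respectively.
\end{enumerate}
Conversely, given $\pi$ and $L'$ as in \textup{(i)} or \textup{(ii)}, the preimage of $L'$ in $G$ acts on $M$ with cohomogeneity one if and only if $K=H'N$. Here $H'$ is the image of $H$ in $G'$, and $N$ is a principal isotropy group of $K$ on $L'\backslash G'$.
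\end{thm}

Recall that an irreducible symmetric space of compact type is of \emph{type~I} if its isometry group is simple, and is otherwise a simple Lie group.

\begin{thm}\label{thm:sym}
Up to orbit equivalence, the indecomposable cohomogeneity one actions on simply connected symmetric spaces of compact type are exactly those obtained from standard diagrams as follows: choose some tips labelled by symmetric subgroups, at most one on each edge, and divide the corresponding edges by them.

In particular, such a space has at most three factors of type~I. If it is reducible and all its factors are of type~I, then the action is orbit equivalent to one in Table~\ref{t:typeI}.
\end{thm}

\begin{table}[ht]\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
Group & Space & Conditions\\ \hline\hline
$S$ & $S/C\times S/D$ & $C,D$ symmetric, as in (a)\\ \hline\hline
$\U n$ & $S^{2n-1}\times\Gr_p(\C^n)$, \ $S^{2n-1}\times\SU n/\SO n$ & $n\ge3$\\ \hline
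$\Sp n\Sp1$ & $S^{4n-1}\times\Gr_p(\H^n)$, \ $S^{4n-1}\times\Sp n/\U n$ & $n\ge2$\\ \hline
$\Sp n$ & $\CP^{2n-1}\times\Gr_p(\H^n)$ & $n\ge2$\\ \hline
$\Spin7$ & $S^7\times\Gr_3(\R^7)$, \ $\Gr_3(\R^8)\times S^6$ & spin action on $\R^8$\\ \hline
$\Spin9$ & $S^{15}\times\Gr_p(\R^9)$ & $p\le3$\\ \hline
$\G$ & $S^6\times\G/\SO4$ & \\ \hline
$\SO{2n-1}$ & $\SO{2n}/\U n\times S^{2n-2}$ & $n\ge4$\\ \hline
$\U{2n-1}$ & $\SU{2n}/\Sp n\times\CP^{2n-2}$ & $n\ge3$\\ \hline\hline
$\U n\U1$ & $S^{2n-1}\times S^{2n-1}$ & $n\ge3$\\ \hline
$\U{2n-1}\U1$ & $S^{4n-3}\times\SU{2n}/\Sp n$ & $n\ge3$\\ \hline
$\Sp n\Sp1\Sp1$ & $S^{4n-1}\times S^{4n-1}$ & $n\ge2$\\ \hline
$\Sp n\Sp1$ & $S^{4n-1}\times\CP^{2n-1}$ & $n\ge2$\\ \hline\hline
$\Spin8$ & $S^7\times S^7\times S^7$, \ $S^7\times S^7\times\Gr_2(\R^8)$ & action via $V_1,V_2,V_3$\\ \hline
\end{tabular}
\medskip
\caption{Indecomposable cohomogeneity one actions on products of symmetric spaces of type~I. The four parts come from (a), (c), (d), (f).}\label{t:typeI}
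\end{table}

Several entries of Table~\ref{t:typeI} are known examples, see~\cite{DK,K17}. Together with~\cite{K02,SLS,OST} and the classical Euclidean case, Theorem~\ref{thm:sym} completes the classification of cohomogeneity one actions on simply connected symmetric spaces.

It also completes the classification of polar actions on simply connected symmetric spaces of compact type, and in particular that of hyperpolar actions, a problem posed in~\cite{HPTT}. Indeed, up to orbit equivalence, a polar action is a product of trivial actions, hyperpolar actions and polar actions on spaces of rank one, by~\cite{Ly} and~\cite[Theorem~5.5]{KL}. The rank one case is known~\cite{PT,GK}. By~\cite[Theorem~B]{K17}, a hyperpolar action splits into transitive actions, Hermann actions and indecomposable actions of cohomogeneity one.

We use several ideas from~\cite{HPTT,K17}: lifting an action to the group, passing to the isotropy group of a point in one factor, and appealing to Onishchik's list of factorizations of simple groups~\cite{On}. Subdivision is the expansion of a group factor in~\cite{K17}, where a graph is also used to describe Hermann actions. The main new step is Proposition~\ref{prop:carry}. It shows that, however many simple factors there are, the failure of transitivity is visible on a path, a cycle or a star with three branches.

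We do not enumerate the subgroups $H'$ that satisfy the condition $K=H'N$ in Theorem~\ref{thm:hom}; for a given space this condition has to be checked. Such an enumeration would classify the actions up to conjugacy rather than orbit equivalence.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Conventions}

All groups are compact and connected. Intersections, centralizers and isotropy groups are replaced by their identity components. Cohomogeneity depends only on Lie algebras, so we name groups up to local isomorphism, and an embedding is a homomorphism with finite kernel. Real Grassmannians are oriented. For a simple subgroup $S$ of a simple group $G$ we write $\widehat S=S\cdot Z_G(S)$.

Conjugating a tip or an embedding, applying an automorphism to an edge, or exchanging the sides of an edge changes the action of a diagram by an isometry. Diagrams are listed up to these operations. We call a diagram transitive, indecomposable, and so on, if the action of its group is.

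If $U$ acts on $X\times Y$ and is transitive on $X$, then its cohomogeneity equals that of an isotropy group $U_x$ on $Y$. We refer to this reduction as \emph{fixing} $X$. The cohomogeneity on an equivariant quotient is never larger than the original one.

\begin{lem}\label{lem:same}
Let $U\subset U'$ act on a connected manifold. If $U$ has cohomogeneity one and $U'$ is intransitive, then they have the same orbits.
\end{lem}

\begin{proof}
If $Ux$ is a hypersurface, then it is open and closed in $U'x$, so $Ux=U'x$. Such points $x$ are dense, and the claim follows from the compactness of $U$.
\end{proof}

\subsection{Factorizations of simple groups}

Two proper subgroups $X,Y$ of a simple group $G$ are \emph{complementary} if $XY=G$. This depends only on their conjugacy classes. A proper subgroup is \emph{large} if it has a complement.

\begin{thm}[{Onishchik~\cite[Table~7]{On}}]\label{thm:on}
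Two proper subgroups $X,Y$ of a simple group $G$ are complementary if and only if, up to automorphisms of $G$, conjugation and order, $X=A$ and $B\subset Y\subset\widehat B$ for a row of Table~\ref{t:on}.
\end{thm}

\begin{table}[ht]\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|l|}\hline
$G$ & $A=\widehat A$ & $B$ & $\widehat B$ & $I=A\cap\widehat B$\\ \hline\hline
$\SU{2n}$, $n\ge2$ & $\Sp n$ & $\SU{2n-1}$ & $\U{2n-1}$ & $\Sp{n-1}\U1$\\ \hline
$\SO{2n}$, $n\ge4$ & $\SO{2n-1}$ & $\SU n$ & $\U n$ & $\U{n-1}$\\ \hline
$\SO{4n}$, $n\ge2$ & $\SO{4n-1}$ & $\Sp n$ & $\Sp n\Sp1$ & $\Sp{n-1}\Sp1$\\ \hline
$\SO8$ & $\SO7$ & $\Spin7$ & $\Spin7$ & $\G$\\ \hline
$\SO{16}$ & $\SO{15}$ & $\Spin9$ & $\Spin9$ & $\Spin7$\\ \hline
$\SO7$ & $\G$ & $\SO6$ & $\SO6$ & $\SU3$\\ \hline
$\SO7$ & $\G$ & $\SO5$ & $\SO5\SO2$ & $\U2$\\ \hline
\end{tabular}
\medskip
\caption{Factorizations of simple groups.}\label{t:on}
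\end{table}

The projection $I\to B$ is an embedding, so we regard $I$ as a subgroup of both $A$ and $B$. In the last row its image in $\Spin5=\Sp2$ is $\Sp1\U1$. We call a subgroup of a simple group $S$ \emph{small} if, for some row with $S\cong A$ or $S\cong B$, it is contained in a copy of $I$.

We record some consequences of the table. A large subgroup $X$ has a unique simple normal subgroup $X^\m$ of rank at least two, its \emph{main part}. The centralizer of $X^\m$ has rank at most one, and $X^\m$, $X$, $\widehat{X^\m}$ have the same complements. For fixed $G\ne\Spin8$, the groups in column $A$ are isomorphic to each other and to no group in column $B$. In $\Spin8$ the main parts of complementary pairs are $\Spin7_i$ and $\Spin k_j$, with $i\neq j$ and $k\in\{5,6,7\}$.

\begin{lem}\label{lem:fact}
Let $S$ be a simple group.
\begin{enumerate}
\item[(i)] Two small subgroups of $S$ are never complementary.
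\item[(ii)] If $R_1,R_2,R_3\subset S$ are pairwise complementary, then $S=\Spin8$ and, up to order and automorphisms, $R_1=\Spin7_1$, $R_2=\Spin7_2$ and $R_3^\m=\Spin k_3$.
\item[(iii)] If $R_1,R_2,R_3$ are proper subgroups, then $S$ is intransitive on $\prod_iS/R_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The only groups in columns $A$ and $B$ that have factorizations are $\SU{2n}$ and $\Spin7$. In $\SU{2n}$ one factor must be $\Sp n$, whereas small subgroups lie in $\U{2n-1}$. In $\Spin7$ one factor must contain $\Spin5$, whereas small subgroups lie in $\G$, $\U3$ or $\Sp1\Sp1$.

(ii) If $S\neq\Spin8$, the main parts of a complementary pair lie in different columns, which is impossible for three groups. In $\Spin8$ every complementary pair contains a $\Spin7$, and the claim follows.

(iii) Otherwise the $R_i$ are as in (ii), and $R_1\cap R_2=\G$ is complementary to $R_3$. But $\G$ is not large in $\Spin8$.
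\end{proof}

\subsection{Branches and residues}\label{ss:branches}

A diagram is \emph{admissible} if each embedding at a node is an isomorphism or has large image. It is \emph{level} if all these embeddings are isomorphisms. The same terms apply to a \emph{branch} at $S$, by which we mean a path
\[
C\subset G_1\supset S_1\subset G_2\supset\dots\subset G_k\supset S
\]
from a tip to a node $S$. The group of the branch is $W\times S$, where $W$ is the product of $C$, the groups of the nodes $S_i$, and $Z_{G_k}(S)$. If this group is transitive on $X=\prod G_i$, then $X/W=S/R$ for a subgroup $R\subset S$, which we call the \emph{residue}. If a diagram consists of transitive branches at $S$ with residues $R_1,\dots,R_d$, then its cohomogeneity is that of $S$ on $\prod_iS/R_i$.

Residues are computed recursively by fixing one edge after another. Put $C_1=C$. For $k>1$, suppose that the branch at $S_{k-1}$ is transitive with residue $R'$, and put $C_k=R'\cdot Z_{G_k}(S_{k-1})$. Then
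\begin{equation}\label{eq:rec}
\text{the branch at $S$ is transitive}\iff G_k=C_k\widehat S,
\end{equation}
and in that case $R$ is the projection of $C_k\cap\widehat S$ to $S$.

\begin{lem}\label{lem:res}
For an admissible transitive branch the following hold.
\begin{enumerate}
\item[(i)] The subgroups $C_k\subset G_k$ and $R\subset S$ are proper.
\item[(ii)] If $S\ne G_k$, then $R$ is small.
\item[(iii)] If $R$ is a maximal subgroup of $S$ and is not small, then the branch is level.
\end{enumerate}
\end{lem}

\begin{proof}
By induction $R'\ne S_{k-1}$. Hence $C_k$ is proper: either $S_{k-1}=G_k$ and $C_k=R'$, or $C_k\subset\widehat S_{k-1}\neq G_k$. If $S=G_k$, then $R=C_k$. Otherwise $C_k$ and $\widehat S$ are complementary and $S$ is large, so $R$ is small. This proves (i) and (ii).

For (iii), consider the last embedding along the branch that is not an isomorphism. If it is of the form $G_i\supsetneq S_i$, then $R$ is small. If it is of the form $S_{i-1}\subsetneq G_i$, then $R=C_i\subsetneq\widehat S_{i-1}\subsetneq G_i$ is not maximal.
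\end{proof}

\subsection{Known cohomogeneity one actions}

We need the following cases of the classification on irreducible symmetric spaces. The groups named in (ii)--(iv) are maximal subgroups, so containment in them follows from orbit equivalence.

\begin{thm}\label{thm:known}
Let a subgroup $Q$ of the isometry group act with cohomogeneity one on $M$. Up to conjugacy, the following hold.
\begin{enumerate}
\item[(i)] If $M=S^{N-1}$ with $N\ge7$ odd, then $Q$ is reducible on $\R^N$~\cite{HL}.
\item[(ii)] If $M=\CP^{n-1}$ with $n\ge3$, then $Q$ lies in a group $C$ of row~1 of Table~\ref{t:towers}, and all these groups have cohomogeneity one~\cite{Ta}.
\item[(iii)] The same holds for $M=\HP^{n-1}$, $n\ge2$, and row~2~\cite{DA,Iw,HL}.
\item[(iv)] If $M=\Gr_p(\R^N)$ with $N$ odd and $3\le p<N/2$, then $Q\subset\SO{N-1}$, or $N=7$ and $Q\subset\G$~\cite[Theorem~B]{K02}.
\end{enumerate}
\end{thm}

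\begin{lem}\label{lem:gr}
Let $Q$ be a group of linear isometries of $\F^N$, where $\F=\R$ or $\C$, and let $1\le p<N$. The cohomogeneity of $Q$ on $\Gr_p(\F^N\oplus\F)$ is one if $Q$ is transitive on the orthonormal $p$-frames of $\F^N$. It is greater than one if $Q$ is intransitive on $\Gr_p(\F^N)$.
\end{lem}

\begin{proof}
Let $e$ be a unit vector in the last summand. The orbits of $\SO N$ or $\U N$ consist of the spans of $v_1,\dots,v_{p-1},\cos t\,v_p+\sin t\,e$, where $t$ is fixed and $(v_1,\dots,v_p)$ runs through the orthonormal frames. This gives the first claim. The second follows from Lemma~\ref{lem:same}, as $\Gr_p(\F^N)$ is one of these orbits.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to paths, stars and cycles}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $U$ act isometrically on $G=\prod_{e\in E}G_e$. Passing to a finite cover, we may assume that $U$ is the product of a torus and simply connected simple groups $U_v$, $v\in V$. We call the factors $G_e$ edges. The action is given by a homomorphism $\rho_h\colon U\to G_e$ for each side $h$ of each edge $e$.

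We say that $U$ \emph{carries} a diagram if the edges of the diagram are distinct factors of $G$, a tip at a side $h$ is labelled by $\rho_h(U)$, and each node is labelled by some $U_v$, embedded by the maps $\rho_h$. The other factors of $U$ commute with $U_v$. Hence $U$ acts on the product of these edges through the group of the diagram.

\begin{prop}\label{prop:carry}
If $U$ acts on $G$ with cohomogeneity one, then $U$ carries an intransitive admissible diagram which is a level cycle, a path, or a star with three branches.
\end{prop}

The rest of this section is devoted to the proof.

\subsection{Clusters}

Call a side $h$ of $e$ \emph{full} if $\rho_h(U)=G_e$. Then exactly one $U_v$ acts nontrivially on this side. An edge is \emph{level} if both its sides are full, an \emph{arrow} if exactly one is, and \emph{special} otherwise. The full side of an arrow is its \emph{head}, and the other side is its \emph{tail}.

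A level edge joins the two elements of $V$ that act on its sides, so the level edges form a graph on $V$. A cycle or loop in this graph is a level cycle carried by $U$. Fixing all its edges but one, we obtain the conjugation action of a simple group twisted by an automorphism. This action is intransitive, and we are done.

We may therefore assume that the graph is a forest. We call its components \emph{clusters}. The groups $U_v$ in a cluster are isomorphic, and we call their dimension the dimension of the cluster. We say that the head of an arrow lies in the cluster of the $U_v$ that acts on it.

\subsection{Ridges}

A \emph{ridge} is an admissible path carried by $U$ of the form
\[
C\subset G_1\subset\dots\subset G_j\supset\dots\supset G_k\supset D.
\]
Here the $G_i$ are the edges, inclusions between edges may be isomorphisms, and each node is the smaller of its two edges. A special edge is a ridge with $k=1$.

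Suppose that the ridge is transitive. Fixing all edges except $G_1$ and using Lemma~\ref{lem:res}(i), we see that $C$ is large in $G_1$. So there is a unique $a\in V$ such that $U_a$ is mapped onto $C^\m$. In the same way $D^\m$ determines $b\in V$. We call $a$ and $b$ the \emph{feet} of the ridge.

\begin{lem}\label{lem:ridge}
A transitive ridge has the following properties.
\begin{enumerate}
\item[(i)] $G_j=C^\m D^\m$.
\item[(ii)] On each of its sides exactly one $U_v$ of rank at least two acts nontrivially, namely the adjacent node or foot.
\item[(iii)] Replacing the tip $C$ by the node $U_a$ gives an admissible transitive branch with small residue.
\end{enumerate}
\end{lem}

\begin{proof}
Fixing all edges except $G_j$ gives $G_j=(CZ)(DZ')$, where $Z$ centralizes $G_1$ and $Z'$ centralizes $G_k$. Both factors are proper, and their main parts are $C^\m$ and $D^\m$. This proves (i). The image of a node or foot on a side is the whole edge or a large simple subgroup, so it has rank at least two and its centralizer has rank at most one. This proves (ii). Part (iii) follows from $C\subset\widehat{C^\m}$ and Lemma~\ref{lem:res}(ii).
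\end{proof}

\subsection{Proof of Proposition~\ref{prop:carry}}

We insert the non-level edges one at a time into a family of \emph{blocks}, and stop if an intransitive path or star appears. Each block is a transitive ridge or a single arrow. A ridge \emph{occupies} the clusters of its nodes and feet, and a single arrow occupies the cluster of its head. We maintain the following conditions.
\begin{enumerate}
\item[(B1)] No edge belongs to two blocks, and no cluster is occupied by two blocks.
\item[(B2)] A cluster occupied by a ridge contains either exactly one foot and no node of the ridge, or no foot, one run of consecutive nodes, and the head of an arrow of the ridge.
\end{enumerate}

First we insert the special edges, each as a new ridge. Then we insert the arrows in order of decreasing dimension. Let $e$ be the next arrow and $c$ the cluster of its head. There are three cases.
\begin{enumerate}
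\item[(1)] If $c$ is unoccupied, then $e$ becomes a new block.
\item[(2)] If $c$ contains the head of a single arrow or the foot of a ridge, we join $e$ to it by the path of level edges in $c$. The result is a ridge, which replaces the old block.
\item[(3)] If $c$ contains nodes of a ridge, we join $e$ to the nearest of these nodes by level edges in $c$. The result is an admissible star carried by $U$. Its three branches are transitive and have proper residues. It is intransitive by Lemma~\ref{lem:fact}(iii), and we stop.
\end{enumerate}

Whenever a new ridge is formed, we stop if it is intransitive. Otherwise it has one or two new feet. Their dimension is smaller than that of every arrow inserted so far. By (B2), a new foot therefore cannot lie in a cluster that contains a node of a ridge or the head of a single arrow. So (B1) and (B2) can fail only if a new foot lies in the same cluster as another foot.

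If these two feet belong to different ridges, we join them by the path of level edges in their cluster. This gives an admissible path carried by $U$. It is intransitive by Lemmas~\ref{lem:ridge}(iii) and~\ref{lem:fact}(i), and we stop.

Suppose instead that they are the two feet of one ridge. Then $C^\m\cong D^\m$. By Lemma~\ref{lem:ridge}(i) and Table~\ref{t:on}, both are $\Spin7$ and all $k$ edges of the ridge are $\Spin8$. Add the $l\ge0$ level edges joining the feet. On the product of these $k+l$ edges, $U$ acts through at most $k-1$ copies of $\Spin8$ and $l+1$ copies of $\Spin7$. Its cohomogeneity is thus at least $28-21=7$, a contradiction.

It remains to show that the procedure does stop. Suppose not, so that every non-level edge lies in a block. We will show that $U$ is transitive.

Since the clusters are trees, $\prod_vU_v$ is transitive on the product of the level edges. The isotropy group of the identity is $\prod_cU_c$, where $U_c$ is a diagonal subgroup of $\prod_{v\in c}U_v$. For a block $\beta$, let $X_\beta$ be the product of its non-level edges, and let $N_\beta$ be the product of the $U_c$ over the clusters that it occupies.

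The group $N_\beta$ is transitive on $X_\beta$. For a single arrow this holds because $U_c$ is mapped onto the head and, by dimension, acts trivially on the tail. For a ridge, choose $G_j$ to be a non-level edge of maximal dimension. Every other non-level edge is an arrow whose head faces $G_j$, and we fix it using the cluster of its head. By (B2) and Lemma~\ref{lem:ridge}(ii), what remains is the action of $C^\m\times D^\m$ on $G_j$. This is transitive by Lemma~\ref{lem:ridge}(i).

Now order the blocks: first the single arrows of rank one, then the ridges, and then the other single arrows by increasing dimension. We claim that $N_\beta$ acts trivially on $X_{\beta'}$ whenever $\beta'$ precedes $\beta$. If $\beta'$ is a ridge, the clusters of $\beta$ have rank at least two, so this follows from (B1) and Lemma~\ref{lem:ridge}(ii). If $\beta'$ is a single arrow, $N_\beta$ acts trivially on its head by (B1). It acts trivially on its tail because the clusters of $\beta$ have dimension at least $\dim X_{\beta'}$, while the tail is not full.

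We can therefore move the components of any point to the identity, one block after another. Hence $U$ is transitive on $G$, a contradiction. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The classification on semisimple Lie groups}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Towers}

\begin{lem}\label{lem:towers}
The towers are exactly the admissible transitive branches at $S$ of the form $S\subsetneq H_1\subsetneq\dots\subsetneq H_k\supset D$, with $k\ge1$, nodes $H_1,\dots,H_{k-1}$, and $D=\widehat{D^\m}$. Their residues are the groups $R$ in Table~\ref{t:towers}.
\end{lem}

\begin{proof}
By~\eqref{eq:rec}, the branches with $k=1$ are $A\subset G\supset\widehat B$ and $B\subset G\supset A$ from Table~\ref{t:on}, both with residue $I$. Since $\SU4=\Spin6$ and $\Sp2=\Spin5$, these are the towers with $k=1$.

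A branch at $S$ with residue $R$ extends to a large simple subgroup $S'\subset S$ if and only if $R$ and $S'$ are complementary. Among the pairs $(S,R)$ in Table~\ref{t:towers}, this happens only in the following cases. The pairs $(\SU{2n},\U{2n-1})$ and $(\SU4,\SU3)$ extend to $\Sp n$ and $\Sp2$, giving rows~3 and~4. The pair $(\Spin7,\G)$ extends to $\SU4$ and to $\Sp2$, giving rows~5 and~3. This produces all the longer towers and no others.
\end{proof}

\begin{lem}\label{lem:C}
In each row of Table~\ref{t:towers}, the groups $C$ act with cohomogeneity one on $S/R$. Every subgroup $Q\subset S$ of cohomogeneity one on $S/R$ is conjugate to a subgroup of one of them.
\end{lem}

\begin{proof}
We use Theorem~\ref{thm:on} to decide transitivity, and the fact that $C$ on $S/R$ and $R$ on $S/C$ have the same cohomogeneity. Rows~1 and~2 are Theorem~\ref{thm:known}(ii) and (iii).

\emph{Rows 3 and 4.} The spaces $\CP^{2n-1}$ and $S^7$ fibre over $\HP^{n-1}$, on which no proper subgroup is transitive. So $Q$ lies in a group of row~2. The group $\Sp p\Sp{n-p}$ has cohomogeneity one already on $S^{4n-1}$. The group $\U n$ acts on $\C^{2n}=\C^n\oplus(\C^n)^*$ and has the two invariants $|x|$ and $|y(x)|$ on $\CP^{2n-1}$. The group $\Sp1$ has too small a dimension.

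\emph{Row 5.} A subgroup that is transitive on $\CP^3$ contains $\Sp2$, so it is transitive on $S^7$. Hence $Q$ lies in $\U3$, $\SUU22$ or $\SO4$, by row~1. The first two have cohomogeneity one on $S^7$. The last has the two invariants $|x|$ and $\langle x,y\rangle$ on the unit sphere of $\R^4\oplus\R^4$.

\emph{Row 6.} The maximal subgroups of $\Spin7$ are $\G$, $\Spin3\Spin4$, $\SU4$ and $\Sp2\U1$. The first two have cohomogeneity one on $S^7$. If $Q\subset\SU4$, then $Q$ lies in $\U3$ or in $\SUU22=\Spin4\Spin2$, by row~5. If $Q\subset\Sp2\U1$, its projection to $\Sp2$ is proper and has cohomogeneity one on $\CP^3$. By row~3, again $Q\subset\Spin4\Spin2\subset\Spin4\Spin3$.

\emph{Row 7.} Here $S^{15}$ fibres over $S^8$, on which no proper subgroup is transitive. So $Q\subset\Spin p\Spin{9-p}$ with $p\le4$, by Theorem~\ref{thm:known}(i). The group $R$ acts on $\R^9=\R^8\oplus\R$ by the spin representation. It is transitive on the $3$-frames of $\R^8$ but not on $\Gr_4(\R^8)$. By Lemma~\ref{lem:gr}, exactly $p\le3$ occurs.

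\emph{Rows 8 and 9.} The maximal subgroups of $\G$ are $\SU3$, $\SO4$ and a group of dimension three. The first two have cohomogeneity one on $S^6$. All three have dimension at most $8$, while $\dim\G/\U2=10$.

\emph{Row 10.} The space $S/R$ fibres over $S^{2n-2}$. If $Q$ is transitive on this sphere, then $n=4$ and $Q=\G$, which has cohomogeneity one on $S/R$ by row~6. Otherwise $Q\subset\SO p\SO{2n-1-p}$ with $p\le n-1$. The group $\U{n-1}$ is transitive on $S^{2n-3}$, but not on $\Gr_p(\R^{2n-2})$ for $2\le p\le n-1$. So exactly $p=1$ occurs, by Lemma~\ref{lem:gr}.

\emph{Rows 11 and 13.} The group $R$ acts on $\R^{4n-4}\oplus\R^3$, respectively on $\R^8\oplus\R^7$, and is transitive on the product of the two unit spheres. So $\SO{4n-2}$ and $\SO{14}$ have cohomogeneity one on $S/R$. The space $S/R$ fibres over $\Gr_3(\R^{4n-1})$, respectively $\Gr_7(\R^{15})$, on which no proper subgroup is transitive. By Theorem~\ref{thm:known}(iv), it remains to exclude $\G$ in row~11 with $n=2$. There $R=\Sp1\Sp1$ acts on the spin representation as on $\R^4\oplus\R^3\oplus\R$, so its cohomogeneity on $S^7=\Spin7/\G$ is at least two.

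\emph{Row 12.} The space $S/R$ fibres over $\CP^{2n-2}$, on which no proper subgroup is transitive. By row~1, $Q$ lies in $\SO{2n-1}$ or in $\SUU p{2n-1-p}$ with $p\le n-1$. The first is excluded because $\dim S/R-\dim\SO{2n-1}=2n-3>1$. The group $R$ is transitive on the unit sphere of $\C^{2n-2}$, but not on $\Gr_p(\C^{2n-2})$ for $2\le p\le n-1$. So exactly $p=1$ occurs, by Lemma~\ref{lem:gr}.
\end{proof}

\begin{lem}\label{lem:pairs}
Let $R,R'$ be the residues of two towers over $S$. Then $R\times R'$ acts on $S$ with cohomogeneity one if and only if the towers belong to one of the pairs of rows~\eqref{eq:pairs}.
\end{lem}

\begin{proof}
For each pair in~\eqref{eq:pairs}, the residue of one row appears in the last column of the other, so Lemma~\ref{lem:C} applies. We exclude the other pairs with the same $S$.

Row~9 and the pair $(6,11)$ were excluded in the proof of Lemma~\ref{lem:C}. For $(3,3)$, $(3,4)$ and $(4,4)$, note that $\Sp{n-1}\U1$ preserves a splitting of $\C^{2n}$ into three complex subspaces. For $(5,5)$, the group $\SU3$ preserves a splitting of $\R^8$ into three subspaces. For $(7,7)$ and $(7,10)$, the groups $\Spin7$ and $\U4$ lie in $\Spin8$ and are reducible on one of its half-spin representations. So they have at least three summands in $\R^{16}$.

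For $(12,12)$ we have $\dim S-2\dim R=2n-4\geq2$. Finally, if $S=\SO{2q+1}$ and both towers are from rows~10, 11 or~13, then $\dim R,\dim R'\le q^2$. The cohomogeneity is then at least $q(2q+1)-2q^2=q\ge3$.
\end{proof}

\subsection{The classification}

\begin{prop}\label{prop:std}
Consider an admissible indecomposable diagram of cohomogeneity one which is a level cycle, a path, or a star with three branches. After enlarging its tips, it becomes a standard diagram.
\end{prop}

\begin{proof}
By indecomposability, every branch that omits an edge of the diagram is transitive.

\emph{Cycles.} Fixing all edges but one gives the conjugation action of a simple group $S$ twisted by an automorphism $\sigma$. Its cohomogeneity is the rank of the fixed point group of $\sigma$, see~\cite{HPTT,K02}. This rank is one exactly in the two cases of~(b).

\emph{Stars.} Any two of the three branches together are transitive. So the residues are pairwise complementary, and they are as in Lemma~\ref{lem:fact}(ii). The cohomogeneity is that of $R_1\cap R_2=\G$ on $\Spin8/R_3$. The group $\G$ acts on $V_3=\R^7\oplus\R$. It is transitive on the $2$-frames of $\R^7$ but not on $\Gr_3(\R^7)$.

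By Lemma~\ref{lem:gr}, the cohomogeneity is one for $R_3=\Spin7_3$ and for $R_3=\Spin6_3\Spin2$, and it is greater than one if $R_3^\m=\Spin5_3$. It is also greater than one for $R_3=\Spin6_3$, since the components in $\R$ of the two vectors of a $2$-frame are invariant. The remaining residues are maximal, and $\Spin8$ has no small subgroups. By Lemma~\ref{lem:res}(iii) the branches are level, and we obtain~(f).

\emph{Paths with a peak.} Consider the sequence $G_1\supset S_1\subset G_2\supset\dots\subset G_r$ of edges and nodes. A \emph{peak} is a run of isomorphic groups $P$ in this sequence that is preceded and followed by strictly smaller nodes $S'$ and $S''$. Suppose there is one. Let $R'$ and $R''$ be the residues of the two branches that end at $S'$ and $S''$ and avoid the peak. Put $X=R'Z_P(S')$ and $Y=R''Z_P(S'')$. The cohomogeneity of the path is that of $X\times Y$ on $P$.

The branches that cross the peak are transitive too, so $P=X\widehat{S''}=\widehat{S'}Y$ by~\eqref{eq:rec}. Since the centralizers have rank at most one, $X^\m\subset R'\subsetneq S'$ and $Y^\m\subset R''\subsetneq S''$. Therefore
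\[
P=X^\m S''=S'S''=S'Y^\m.
\]
If $P\ne\Spin8$, one of $S',S''$ lies in column $B$ of Table~\ref{t:on}, say $S''$. Then $X^\m$ and $S'$ both lie in column $A$, so they are isomorphic, a contradiction.

Hence $P=\Spin8$. As $X^\m$ and $Y^\m$ are smaller than $\Spin7$, we may take $S'=\Spin7_1$ and $S''=\Spin7_2$. Then $X=R'$ and $Y=R''$, and each of these is $\Spin6$, $\Spin5\Spin2$ or $\Spin5$. Cohomogeneity one requires $\dim X+\dim Y\ge27$, so both are $\Spin6$. This group is maximal in $\Spin7$ and is not small. By Lemma~\ref{lem:res}(iii) both branches are level, and we obtain~(e).

\emph{Paths without a peak.} The sequence first decreases and then increases, both in the weak sense. If it is constant, we have~(a). Otherwise let $S$ be its smallest term. At one or both ends of the run of terms equal to $S$, we find a subdivided branch $S\subsetneq H_1\subsetneq\dots\subsetneq H_k\supset D$. It is transitive, so $D$ is large.

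We may replace $D$ by $\widehat{D^\m}$. Indeed, fixing all edges except the one at this tip gives a proper subgroup of $H_k$ that is not complementary to $D$. Hence it is not complementary to $\widehat{D^\m}$ either, and the path remains intransitive. After this replacement the branches are subdivided towers, by Lemma~\ref{lem:towers}.

If there is one tower, the cohomogeneity is that of the opposite tip on $S/R$. We enlarge that tip by Lemma~\ref{lem:C} and obtain~(c). If there are two towers, Lemma~\ref{lem:pairs} gives~(d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $U$ act indecomposably with cohomogeneity one, and take the diagram given by Proposition~\ref{prop:carry}. It contains all factors of $G$, because $U$ is intransitive on the product of its edges. By Lemma~\ref{lem:same}, its group has the same orbits as $U$. The same holds after the enlargement of tips in Proposition~\ref{prop:std}.

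Conversely, subdivision does not change the cohomogeneity, since the quotient by the new node is the multiplication map $G_e\times G_e\to G_e$. For (a) the cohomogeneity is one by definition. For (b) and (f) we computed it in the last proof, and for (c) and (d) it is given by Lemmas~\ref{lem:C} and~\ref{lem:pairs}. For (e) it is the cohomogeneity of $\SU4$ on the orthonormal $2$-frames of $\R^8$. This equals that of $\SU3$ on $S^6\subset\R\oplus\C^3$, which is one.

Finally, delete an edge from a standard diagram. By~\eqref{eq:rec}, a transitive branch stays transitive when it is continued by an edge whose far node is isomorphic to that edge. So the remaining pieces are transitive. In (c) and (d) this uses Lemma~\ref{lem:towers}. In (e) and (f) it uses that $\Spin7_i$ and $\Spin k_j$ are complementary for $i\ne j$. Hence the diagram is indecomposable.
\end{proof}

\subsection{Repetitions}

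\begin{prop}\label{prop:max}
Consider a standard diagram. In case \textup{(a)}, assume that $(C,D)$ is maximal among non-complementary pairs of proper subgroups. In case \textup{(d)} with $S=\G$ or $S=\Spin7$, assume that $S$ occurs as an edge. Then the group of the diagram is the largest connected group of isometries with its orbits. So two such diagrams give orbit equivalent actions only if their groups are conjugate in the isometry group. The excluded diagrams have the same orbits as diagrams of type~\textup{(a)}.
\end{prop}

\begin{proof}
Let $\mathcal D$ be the diagram. By the proof of Theorem~\ref{thm:groups}, the largest connected group with its orbits is the group of a standard diagram $\mathcal D'$ with the same edges.

Splitting a node of $\mathcal D$ into two independent ones makes the action transitive. So sides that meet in $\mathcal D$ also meet in $\mathcal D'$. If further sides met in $\mathcal D'$, then $\mathcal D'$ would be a level cycle and $\mathcal D$ would have a tip. This is impossible, because tips are nontrivial, while no nontrivial subgroup of the group of a level cycle acts on one side only. Thus the two graphs agree.

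A node that is isomorphic to an adjacent edge cannot be enlarged. Any other node is the node $S$ in (d), where by assumption one tower is from row~1 or~2. Then $Z_{H_1}(S)$ is $\U1$ or $\Sp1$ and acts on one side only, so it centralizes the corresponding node of $\mathcal D'$. The centralizer of this group in $H_1$ is $\U n$ or $\Sp n$, so that node is again $S$. The tips cannot be enlarged, by their choice. Hence $\mathcal D'=\mathcal D$.

In the excluded cases of (d), both towers have $k=1$ and the same group $H_1$. We identify the two copies of $H_1$ so that the embeddings of $S$ agree. If $S=\G$, both tips are $\SO6$. If $S=\Spin7_1$, we use an automorphism that fixes $S$ and exchanges $V_2$ and $V_3$ to arrange that the main parts of both tips fix a vector of $V_2$. In both cases the tips are not complementary. So enlarging the node $S$ to $H_1$ gives a diagram of type (a) with the same orbits.
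\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Homogeneous hypersurfaces of\\ homogeneous and symmetric spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
The group $U=L\times H$ acts on $G$ with cohomogeneity one, and its orbits are the preimages of the $L$-orbits. If $U$ is intransitive on $T$, it acts there through a subtorus $T_1$ of codimension one. By Lemma~\ref{lem:same}, its orbits are the fibres of $G\to T/T_1$, and we have~(i).

Now let $U$ be transitive on $T$. Then it is intransitive on $G_s=\prod_eG_e$. For otherwise the orbits of the semisimple part $U_s$ would fibre $G_s$ over a torus. That torus is a point, because $G_s$ is simply connected. So $U_s$ would be transitive on $G_s$ and trivial on $T$, and $U$ would be transitive on $G$.

Let $G'$ be a minimal subproduct of $G_s$ on which $U$ is intransitive. The action on $G'$ is indecomposable of cohomogeneity one. By Propositions~\ref{prop:carry} and~\ref{prop:std}, it factors through the group of a standard diagram whose nodes are simple factors of $U$. Each of these is a factor of $L$ or of $H$, so it meets only left sides or only right sides. Hence the group of the diagram has the form $L'\times K$, where $L'$ and $K$ contain the images of $L$ and $H$. Its preimage in $G\times G$ is connected and intransitive, so it has the same orbits as $U$. This gives~(ii).

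For the converse, the cohomogeneity of the preimage of $L'$ on $M$ equals that of $H'$ on $L'\backslash G'$. Since $H'\subset K$ and $K$ has cohomogeneity one there, it is one if and only if $H'$ is transitive on a principal orbit $K/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Write the irreducible factors of $M$ as $G_e/K_e$ for type~I and as $G_e$ otherwise. If $L$ acts on $M$, then $U=L\times\prod K_e$ acts on $\prod_eG_e$ with the same orbit space. The same holds for all subproducts, so one action is indecomposable of cohomogeneity one if and only if the other is. This shows that the actions in the statement have these properties.

Conversely, given such an action of $L$, apply Propositions~\ref{prop:carry} and~\ref{prop:std} to $U$. On the right side of an edge of type~I only $K_e$ acts, and $K_e$ acts on no other side. So this side is a tip labelled $K_e$. The tip is not enlarged in Proposition~\ref{prop:std}, because $K_e$ is a maximal subgroup of $G_e$. Dividing by these tips proves the first assertion. The second follows because a standard diagram has at most three tips.

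Suppose that $M$ is reducible and all its factors are of type~I. Then every edge has a symmetric tip, so the diagram is a path with two edges or one of the stars in~(f). A path with two edges is of type (a), or of type (c) with $k=1$, or consists of two towers with $k=1$ joined at a node.

The towers with $k=1$ and $D$ symmetric are those in rows 1, 2, 6--10 and~12, the first one in row~3, and the one in row~11 with $n=2$. In the last case, triality identifies $\SO8/\Sp2\Sp1$ with $\Gr_3(\R^8)$. Selecting the symmetric subgroups $C$ in these rows gives the second part of Table~\ref{t:typeI}. The pairs $(1,1)$, $(1,12)$, $(2,2)$ and $(2,3)$ give the third part. The pairs $(6,6)$, $(6,10)$ and $(8,8)$ reduce to type (a) by Proposition~\ref{prop:max}.
\end{proof}

\begin{rmk}
As an illustration of Theorem~\ref{thm:hom}, let $H$ have maximal rank in $G$. This covers all flag manifolds with arbitrary invariant metrics. Then $H$ is the product of $T$ and its intersections with the simple factors of $G$, so every right side of the diagram is a tip of maximal rank. Hence the diagram has at most two edges. By Table~\ref{t:towers} and Proposition~\ref{prop:max}, the base $G'/K$ is either $S/D$ or $S/C\times S/D$ with $(C,D)$ as in (a), or one of
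\[
\CP^{2n-1}\times\Gr_p(\H^n),\quad S^6\times\G/\SU3,\quad S^6\times\G/\SO4,\quad \SO{2n}/\U n\times S^{2n-2}.
\]
\end{rmk}

\end{document}
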